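\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Fully nonlinear subelliptic equations]{$C^{2,\alpha}$ estimates for fully nonlinear\\ subelliptic equations of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fully nonlinear equations built on H\"ormander vector fields of step two, such as the generators of the Heisenberg group. We prove interior $C^{2,\alpha}$ estimates for viscosity solutions when the operator is convex, and interior $C^{1,\alpha}$ estimates without convexity.

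These are the subelliptic counterparts of the theorems of Evans, Krylov, and Caffarelli. They hold for arbitrary ellipticity constants, and their proof needs no subelliptic Krylov--Safonov inequality. The main step is a local semiconvexity estimate obtained by Bernstein's technique.

In particular, the Dirichlet problem for the Pucci equations in a gauge ball of the Heisenberg group has a classical solution.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the interior regularity of solutions to fully nonlinear equations that are elliptic only along a family of vector fields.

Let $X_1,\dots,X_m$, $m\ge2$, be smooth vector fields in a domain $\Omega\subset\R^n$, and let $D_X^2u$ be the symmetric matrix with entries $\frac12(X_iX_ju+X_jX_iu)$. We consider
\begin{equation}\label{eq.main}
F(D_X^2u,p)=f(p)\quad\textrm{for }p\in\Omega .
\end{equation}
Equations of this form govern control problems and games in which the noise acts only along the fields $X_i$. The remaining directions are reached through commutators, and we suppose that one commutator is enough:
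\begin{equation}\label{eq.step}
\textrm{the fields }X_i\textrm{ and }[X_i,X_j]\textrm{ span }\R^n\textrm{ at each point of }\Omega.
\end{equation}
This covers all Carnot groups of step two, contact structures, and the Grushin plane. On the operator we impose
\begin{gather}
\label{eq.F}
\cM^-(M-N)\le F(M,p)-F(N,p)\le \cM^+(M-N),\qquad F(0,p)=0,\\
\label{eq.osc}
|F(M,p)-F(M,q)|\le\omega(d(p,q))\,(1+|M|).
\end{gather}
Here $\cM^+(M)=\Lambda\tr M^+-\lambda\tr M^-$ and $\cM^-(M)=-\cM^+(-M)$ are the Pucci operators with constants $0<\lambda\le\Lambda$, $d$ is the Carnot--Carath\'eodory distance, and $\omega$ is a modulus of continuity.

When $X_i=\de_i$, solutions are $C^{1,\alpha}$ as a consequence of the Krylov--Safonov theorem \cite{KS80}. For convex operators they are $C^{2,\alpha}$, by the theorem of Evans and Krylov \cite{Eva82,Kry82}. Caffarelli \cite{Caf89} obtained both estimates for viscosity solutions and variable coefficients; see \cite{CC95}.

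In the subelliptic case, Schauder estimates are known for linear equations \cite{Xu92,BB07}. For fully nonlinear equations there are comparison principles, barriers, and strong maximum principles \cite{BM06,CT07,BG19}. The classical route to interior regularity, however, passes through the Alexandrov--Bakelman--Pucci estimate and the Harnack inequality for measurable coefficients. The search for these tools motivated the study of convexity in Carnot groups \cite{DGN03,GM04}. As far as we know, even in the Heisenberg group the Harnack inequality has been proved only under restrictions on $\Lambda/\lambda$ \cite{GT11,AGT17}; see also the Cordes estimates in \cite{DM05}. Without such restrictions, one has H\"older estimates in the whole Heisenberg group for equations with a zeroth order term \cite{FV20}, and the Lipschitz and semiconvexity bounds of the general degenerate theory \cite{Kry80,IL90}. In those results the regularity is inherited from global data. To our knowledge, interior $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates for arbitrary $\Lambda/\lambda$ were open already for $\cM^+(D^2_Xu)=0$ in the first Heisenberg group.

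We prove both estimates under \eqref{eq.step}. We write $C_X^{\ell,\alpha}$ for the space of functions whose derivatives of order at most $\ell$ along the fields $X_i$ are bounded and $\alpha$-H\"older continuous with respect to $d$. Our main result is an Evans--Krylov theorem.

\begin{thm}\label{thm.1}
There is $\bar\alpha\in(0,1)$, depending only on $m$, $\lambda$, and $\Lambda$, such that the following holds for $0<\alpha<\bar\alpha$. Assume \eqref{eq.step}, \eqref{eq.F}, and \eqref{eq.osc} with $\omega(r)=Ar^\alpha$, and let $F$ be convex in $M$. Let $f\in C_X^{0,\alpha}(\Omega)$, and let $u\in C(\Omega)$ be a bounded viscosity solution to \eqref{eq.main}. Then, for every $\Omega'\Subset\Omega$, we have $u\in C_X^{2,\alpha}(\Omega')$, the equation holds pointwise, and
\[
\|u\|_{C_X^{2,\alpha}(\Omega')}\le C\left(1+\|u\|_{L^\infty(\Omega)}+\|f\|_{C_X^{0,\alpha}(\Omega)}\right).
\]
The constant $C$ depends only on $X$, $\Omega'$, $\Omega$, $\lambda$, $\Lambda$, $\alpha$, and $A$.
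\end{thm}

Concave operators are covered by passing to $-u$. For general operators we reach every exponent below the Euclidean one. Let $\alpha_1\in(0,1]$ be any number such that interior $C^{1,\alpha_1}$ estimates hold uniformly for all equations $F(D^2u)=0$ in $\R^m$ with ellipticity constants $\lambda,\Lambda$; see \cite[Corollary 5.7]{CC95}.

\begin{thm}\label{thm.2}
Assume \eqref{eq.step}, \eqref{eq.F}, and \eqref{eq.osc}. Let $f$ be bounded and continuous, and let $u\in C(\Omega)$ be a bounded viscosity solution to \eqref{eq.main}. Then, for every $0<\alpha<\alpha_1$ and $\Omega'\Subset\Omega$, we have $u\in C_X^{1,\alpha}(\Omega')$ and
\[
\|u\|_{C_X^{1,\alpha}(\Omega')}\le C\left(1+\|u\|_{L^\infty(\Omega)}+\|f\|_{L^\infty(\Omega)}\right).
\]
The constant $C$ depends only on $X$, $\Omega'$, $\Omega$, $\lambda$, $\Lambda$, $\alpha$, and $\omega$.
\end{thm}

The plan of the proof comes from the work of Fern\'andez-Real \cite{Fer16} on the fully nonlinear Signorini problem. There, a Bernstein argument in the spirit of \cite{AC04} bounds second derivatives from below, with no reference to boundary data. That bound forces the decay of the quantity that separates the problem from a uniformly elliptic one, namely the jump of the normal derivative, and a compactness argument concludes. For us the corresponding quantity is the gradient in the commutator directions. Semiconvexity makes its level sets contain cylinders, and for cylinders the Euclidean weak Harnack inequality suffices.

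The new difficulty is that the usual Bernstein computation does not control second derivatives in the commutator directions. We overcome it by treating the direction of differentiation as a second variable. At a minimum point, the mixed derivatives in the two variables are small, while their antisymmetric part is the second derivative that we need to bound. A two-point version of this argument gives a Lipschitz estimate in all directions, for any $F$.

Several other ideas are borrowed. The two-point arguments follow Ishii and Lions \cite{IL90}, and the reflections and rotations in them are analytic versions of the Brownian couplings in \cite{BCK95,Ken07}. For linear operators, the antisymmetric part of the horizontal Hessian is used in \cite{BaG17} to control the vertical gradient. In obstacle problems for linear hypoelliptic operators, regularity in the degenerate variables is exploited in \cite{DGP07} and, through Bernstein's technique, in \cite{Bow25}. We pass from a Liouville theorem to estimates in the manner of \cite{Caf89,Ser15}. Our results do not include a Harnack inequality for measurable coefficients, nor vector fields of higher step.

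The theorem yields classical solutions of the Dirichlet problem. In the next statement, convexity of the domain is meant in exponential coordinates; the gauge balls are examples.

\begin{cor}\label{cor.1}
Let $Y_1,\dots,Y_m$ be the generators of a Carnot group $\G$ of step two, let $U\subset\G$ be a bounded strictly convex domain, and let $g\in C(\de U)$. Let $F=F(M)$ be convex and satisfy \eqref{eq.F}. Then
\[
F(D_Y^2u)=0\ \textrm{ in }U,\qquad u=g\ \textrm{ on }\de U
\]
has a unique viscosity solution $u\in C(\overline U)$. It is locally $C_Y^{2,\alpha}$ in $U$ for $\alpha<\bar\alpha$. If $F$ is smooth, then $u\in C^\infty(U)$.
\end{cor}

We now fix some notation. A Carnot group of step two is $\G=\R^m\times\R^k$, with points $p=(x,z)$ and product
\[
(x,z)\cdot(x',z')=\left(x+x',\,z+z'+\tfrac12[x,x']\right),
\]
where $[\cdot,\cdot]:\R^m\times\R^m\to\R^k$ is bilinear and skew-symmetric, and its image spans $\R^k$. The $z$ directions are called vertical, and $e\in\R^m$ is identified with $(e,0)$. The generators are the left invariant fields
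\[
Y_i=\de_{x_i}+\tfrac12[x,e_i]\cdot\nabla_z .
\]
The dilations, the gauge, and its balls are
\[
\delta_r(x,z)=(rx,r^2z),\qquad\|p\|=(|x|^4+|z|^2)^{1/4},\qquad B_r=\{\|p\|<r\}.
\]
The symbols $|p|$, $sp$, $\nabla$, and $D^2$ keep their Euclidean meaning. We let $\cP_1$ be the space of affine functions of $x$, and $\cP_2$ the space of polynomials $a+b\cdot x+\frac12Mx\cdot x+c\cdot z$. For such a polynomial, $D_Y^2P=M$. Viscosity solutions are defined with $C^2$ test functions, as in \cite{CIL92}.

Section~\ref{sec.2} contains the Lipschitz and semiconvexity estimates for invariant equations on groups. In Section~\ref{sec.3} we deduce a Liouville theorem and prove the results stated above.

\section{Lipschitz and semiconvexity estimates}\label{sec.2}

In this section $F=F(M)$ satisfies \eqref{eq.F}, and we study
\begin{equation}\label{eq.eps}
F(D_Y^2u)+\eps\Delta_zu=0,\qquad 0\le\eps\le1,
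\end{equation}
on a group $\G$ of step two. Constants that depend only on $\G$, $\lambda$, and $\Lambda$ are called universal. Multiplying $u$ by a positive number replaces $F$ by another operator with the same properties.

\subsection{Preliminaries}

The curve $s\mapsto p\cdot se$ is a straight line with velocity $\sigma(p)e:=(e,\frac12[x,e])$. Hence
\[
D_Y^2u=\sigma^TD^2u\,\sigma,
\]
and Euclidean affine functions solve \eqref{eq.eps}. For a $C^2$ function $\Psi$ of $p=(x,z)$ and $q=(x',z')$, and unit vectors $e,e'\in\R^m$, set
\[
\Psi''(e,e')=\frac{d^2}{ds^2}\Big|_{s=0}\Psi(p\cdot se,q\cdot se'),\qquad
\cV\Psi=\sum_{l=1}^k(\de_{z_l}+\de_{z_l'})^2\Psi,
\]
and
\[
\cC\Psi=m\Lambda\max_{|e|=1}\big(\Psi''(e,e)\big)^++\lambda\min\sum_a\Psi''(v_a,v_a').
\]
The minimum is over all pairs of orthonormal bases $(v_a)$, $(v'_a)$ of one and the same nonzero subspace of $\R^m$, the subspace being arbitrary.

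\begin{lem}\label{lem.two}
Let $u$ and $-v$ be upper semicontinuous, and suppose that $u(p)-v(q)-\Psi(p,q)$ has a local maximum at $(p,q)$. For each $\tau>0$ there are a limiting superjet $(\nabla_p\Psi,M)$ of $u$ at $p$ and a limiting subjet $(-\nabla_q\Psi,N)$ of $v$ at $q$ with the following properties. The norms of $M$ and $N$ are bounded in terms of $\tau$, $|D^2\Psi|$, and $|p|+|q|$. With $M_Y=\sigma(p)^TM\sigma(p)$ and $N_Y=\sigma(q)^TN\sigma(q)$,
\begin{gather}
\label{eq.two1}
M_Ye\cdot e-N_Ye'\cdot e'\le\Psi''(e,e')+\tau,\qquad \tr_z(M-N)\le\cV\Psi+\tau,\\
\label{eq.two2}
\cM^+(M_Y-N_Y)\le\cC\Psi+2m\Lambda\tau,
\end{gather}
where $\tr_z$ is the trace of the vertical block. In particular, if $u=v$ solves \eqref{eq.eps}, then $\cC\Psi+\eps\cV\Psi\ge0$ at $(p,q)$.
\end{lem}

\begin{proof}
The Crandall--Ishii lemma \cite[Theorem 3.2]{CIL92} gives, for each $\tau'>0$, jets with ${\rm diag}(M,-N)\le D^2\Psi+\tau' I$ and with norms bounded in terms of $\tau'$ and $|D^2\Psi|$. For small $\tau'$ this implies \eqref{eq.two1}.

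Let $D=M_Y-N_Y$ and $b=\max_e(\Psi''(e,e))^++\tau$. Since $D-bI\le0$, for every subspace $V\subset\R^m$ we have
\[
\cM^+(D)\le m\Lambda b+\lambda\tr(D-bI)\le m\Lambda b+\lambda\tr_VD.
\]
Computing $\tr_VM_Y$ in the basis $(v_a)$ and $\tr_VN_Y$ in the basis $(v_a')$ gives \eqref{eq.two2}. For a solution, $F(M_Y)-F(N_Y)+\eps\tr_z(M-N)\ge0$, and we let $\tau\to0$.
\end{proof}

We will apply this to functions of $q^{-1}\cdot p=(h,\zeta)$, using
\begin{equation}\label{eq.path}
(q\cdot se')^{-1}\cdot(p\cdot se)=\Big(h+s(e-e'),\ \zeta+\frac s2[h,e+e']+\frac{s^2}2[e,e']\Big).
\end{equation}
Two choices of bases will be needed. The \emph{reflection} along $h\neq0$ is the single pair $e=-e'=h/|h|$. For the second, note that the brackets span $\R^k$, so there is $c_0>0$ such that
\begin{equation}\label{eq.span}
\max_{i,j}\ \zeta\cdot[e_i,e_j]\ge c_0|\zeta|\quad\textrm{for all }\zeta\in\R^k.
\end{equation}
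Given $\zeta\ne0$, take $i,j$ attaining this maximum. The \emph{rotation} of angle $\theta\in(0,1]$ associated with $\zeta$ consists of the pairs $(e_i,\cos\theta\,e_i-\sin\theta\,e_j)$ and $(e_j,\sin\theta\,e_i+\cos\theta\,e_j)$. Each of these pairs $(e,e')$ has $[e,e']=-\sin\theta\,[e_i,e_j]$, and so
\begin{equation}\label{eq.rot}
|e-e'|\le\theta,\qquad\zeta\cdot[e,e']\le-\tfrac12c_0\theta|\zeta|.
\end{equation}

The next lemma collects some standard facts.

\begin{lem}\label{lem.basic}
Let $U\subset\G$ be open and bounded.
\begin{enumerate}[(a)]
\item If $u$ is a subsolution and $v$ a supersolution of \eqref{eq.eps} in $U$, then $w=u-v$ satisfies $\cM^+(D_Y^2w)+\eps\Delta_zw\ge0$. If $w$ is upper semicontinuous in $\overline U$, it attains its maximum on $\de U$.
\item If $U$ is strictly convex and $g\in C(\de U)$, then \eqref{eq.eps} has a unique solution in $C(\overline U)$ with boundary values $g$.
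\item If moreover $F$ is convex and $\eps=0$, this solution is the uniform limit of functions $u_i\in C^\infty(U)\cap C(\overline U)$ that solve \eqref{eq.eps} with $\eps_i=1/i$ and with smooth convex operators $F_i$ satisfying \eqref{eq.F}.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that $w-\varphi$ has a strict local maximum at $p_0$, and let $\Psi=\varphi(p)+i|p-q|^2$. Then $u(p)-v(q)-\Psi$ has local maxima $(p_i,q_i)\to(p_0,p_0)$ with $i|p_i-q_i|^2\to0$. At these points $\cV\Psi=\Delta_z\varphi$ and $\Psi''(e,e)\le D_Y^2\varphi\,e\cdot e+Ci|p_i-q_i|^2$. The inequality for $w$ follows from \eqref{eq.two1}. It prevents $w+t|x|^2$, $t>0$, from having an interior maximum.

(b) For $p_0\in\de U$ there is an affine function $a$ that vanishes at $p_0$ and is positive on $\overline U\setminus\{p_0\}$. For $t>0$ and large $C_t$, the solutions $g(p_0)\pm(t+C_ta)$ are barriers. Thus (a) and Perron's method \cite[Theorem 4.1]{CIL92} apply.

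(c) Mollify $F$ and subtract the value at $0$ to obtain $F_i\to F$, and let $u_i$ be given by (b). Its equation is smooth, convex, and uniformly elliptic in the Euclidean sense, so $u_i$ is smooth by \cite[Theorem 8.1]{CC95} and Schauder theory. The barriers do not depend on $i$. Hence the half-relaxed limits of $u_i$ equal $g$ on $\de U$, and by (a) they coincide with $u$.
\end{proof}

\subsection{Lipschitz estimate}

The next estimate does not require convexity. It is Euclidean, so in the vertical variables it has order two with respect to the dilations.

\begin{prop}\label{prop.Lip}
If $u\in C(\overline{B_1})$ solves \eqref{eq.eps} in $B_1$, then
\[
|u(p)-u(q)|\le C\|u\|_{L^\infty(B_1)}|p-q|\quad\textrm{for }p,q\in B_{3/4},
\]
with $C$ universal.
\end{prop}

\begin{proof}
Assume $|u|\le1$. Let $\eta(q)=(7/8)^4-\|q\|^4$. For $q\in B_{7/8}$ and $p\in\overline{B_1}$ write $q^{-1}\cdot p=(h,\zeta)$, and set
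\[
H=\frac h{\eta(q)},\qquad Z=\frac\zeta{\eta(q)^2},\qquad a=(|H|^4+|Z|^2)^{1/2}.
\]
Let $b=|H|$ if $|H|\ge|Z|$, and otherwise let $b=\tilde b:=\frac12(|Z|+|H|^2/|Z|)$. Then $b$ is continuous, $b\le\tilde b$ whenever $Z\neq0$, and $t/2\le b\le t$ for $t:=\max\{|H|,|Z|\}$. Let $g$ be the concave function with $g(0)=0$ and $g'(r)=1+e^{-\sqrt r}$, so that $g''(0^+)=-\infty$. We claim that
\begin{equation}\label{eq.Lipclaim}
u(p)-u(q)\le K\Psi(p,q),\qquad\Psi:=a+\kappa g(b),
\end{equation}
if $\kappa\in(0,1)$ is small and then $K$ is large, both universal. This is enough, since $\Psi\le C|p-q|$ for $p,q\in B_{3/4}$.

Where \eqref{eq.Lipclaim} fails we have $t\le4/(\kappa K)$. There $p$ stays away from $\de B_1$, and $|p-q|\to0$ as $\eta(q)\to0$. By uniform continuity of $u$, if the claim is false then $u(p)-u(q)-K\Psi$ has a positive maximum at an interior point. At that point $t>0$, and $t$ is as small as we wish.

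Let $\eta_0=\eta(q)$. By \eqref{eq.path}, along the path $(p\cdot\eta_0se,\,q\cdot\eta_0se')$,
\[
H(s)=\mu(s)\big(H+s(e-e')\big),\quad
Z(s)=\mu(s)^2\Big(Z+\frac s2[H,e+e']+\frac{s^2}2[e,e']\Big),
\]
where $\mu(s)=\eta_0/\eta(q\cdot\eta_0se')$. Denoting derivatives at $s=0$ by dots, we have $\mu(0)=1$ and $|\dot\mu|+|\ddot\mu|\le C$. Therefore
\begin{equation}\label{eq.HZ}
|\dot H|+|\ddot H|\le C(t+|e-e'|),\qquad|\dot Z|+|\ddot Z-[e,e']|\le Ct.
\end{equation}
A common vertical displacement of $p$ and $q$ with speed $\eta_0$ leads to the same formulas with $e=e'=0$ and another such $\mu$. Thus the bounds below for $\Psi''(e,e)$ also hold for $\cV\Psi$. Finally, $a=|S|$ with $S=(|H|^2,Z)$, and \eqref{eq.HZ} gives
\begin{equation}\label{eq.a}
\ddot a\le\frac{S\cdot\ddot S+|\dot S|^2}a\le\frac{Z\cdot[e,e']+Ct^2}a.
\end{equation}
There are two cases.

$\bullet$ Suppose $|H|>|Z|$. Then $b=|H|$ nearby, and $\ddot a\le C$ because $a\ge\max\{t^2,|Z|\}$. If $e=e'$ then $|H(s)|=\mu(s)t$, so $\eta_0^2\Psi''(e,e)\le C$. For the reflection along $H$ we have $|H(s)|=\mu(s)(t+2s)$, whose derivative at $0$ is at least $1$. Hence $\eta_0^2\Psi''(e,-e)\le C+\kappa g''(t)$, and
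\[
\eta_0^2(\cC\Psi+\eps\cV\Psi)\le C+\lambda\kappa g''(t).
\]

$\bullet$ Suppose $|H|\le|Z|$. We may replace $b$ by $\tilde b$ without losing the maximum. By homogeneity, $|D\tilde b|\le C$ and $|D^2\tilde b|\le C/t$ as a function of $(H,Z)$. Also $t\le a\le2t$ and $|[e,e']|\le C|e-e'|$. From \eqref{eq.HZ}, \eqref{eq.a}, and the concavity of $g$,
\[
\eta_0^2\Psi''(e,e')\le\frac{Z\cdot[e,e']}a+Ct+C\kappa\frac{|e-e'|^2}t.
\]
This is at most $Ct$ when $e=e'$. Using the rotation associated with $Z$, with angle $\theta=t/\sqrt\kappa$, we get from \eqref{eq.rot}
\[
\eta_0^2(\cC\Psi+\eps\cV\Psi)\le\left(C-c\kappa^{-1/2}\right)t.
\]

Fix $\kappa$ so that the last expression is negative. Then take $K$ so large that $\theta\le1$ and the bound in the first case is negative too. Both cases contradict Lemma~\ref{lem.two}.
\end{proof}

\subsection{Semiconvexity estimate}

We come to the main estimate of the paper. As in \cite[Proposition 2.2]{Fer16}, the auxiliary function is linear in a pure second derivative and contains the square of the gradient. Step 3 is the part that has no Euclidean counterpart.

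\begin{prop}\label{prop.semi}
Let $F$ be convex, and let $u\in C(\overline{B_1})$ solve $F(D_Y^2u)=0$ in $B_1$. Then, in the sense of distributions,
\[
D^2u\ge-C\|u\|_{L^\infty(B_1)}I\quad\textrm{in }B_{1/2},
\]
with $C$ universal.
\end{prop}

\begin{proof}
By Lemma~\ref{lem.basic}(c), it suffices to treat a smooth solution of \eqref{eq.eps} with $F$ smooth and $|u|\le1$. Let $a^{ij}=F_{ij}(D_Y^2u)$ and
\[
Lw=a^{ij}Y_iY_jw+\eps\Delta_zw,\qquad\Gamma(w)=a^{ij}Y_iwY_jw+\eps|\nabla_zw|^2.
\]

\smallskip\noindent{\bf Step 1:} We construct the auxiliary function. For $\xi=(h,\zeta)$, the functions $p\mapsto u(s\xi\cdot p)$ solve \eqref{eq.eps}. Their first two derivatives at $s=0$ are
\[
u^\xi=\nabla u\cdot v,\qquad u^{\xi\xi}=D^2u\,v\cdot v,\qquad\textrm{where }v=\left(h,\zeta-\tfrac12[x,h]\right).
\]
Differentiating the equation in $s$ and using the convexity of $F$,
\begin{equation}\label{eq.lin}
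Lu^\xi=0,\qquad Lu^{\xi\xi}\le0.
\end{equation}
Let $W=\sum(u^\xi)^2$ and $\Sigma=\sum\Gamma(u^\xi)$, where $\xi$ runs over the canonical basis of $\R^{m+k}$. The components of $\nabla u$ are combinations of these $u^\xi$ with affine coefficients. By \eqref{eq.lin} and Proposition~\ref{prop.Lip}, in $B_{3/4}$ we have
\begin{equation}\label{eq.W}
W\le C,\qquad LW=2\Sigma,\qquad\Gamma(W)\le C\Sigma,\qquad|Y_i\nabla u|\le C(1+\sqrt\Sigma).
\end{equation}

Let $\kappa\in(0,1/2)$, to be fixed at the end; the constants $C$ below do not depend on it. Put $K_0=2\kappa^{-5}+2\sup_{B_{3/4}}W$ and
\[
\eta=(3/4)^4-\|p\|^4,\qquad\psi=K\eta^{-8}-W.
\]
We claim that, for $K=K_0$,
\begin{equation}\label{eq.semiclaim}
\frac{d^2}{ds^2}\Big|_{s=0}u(p\cdot s\xi)+\psi(p)\left(|\zeta|^2+\kappa\eta(p)^2|h|^2\right)\ge0
\end{equation}
for all $p\in B_{3/4}$ and all $\xi$. Since $s\mapsto p\cdot s\xi$ is a line with velocity $(h,\zeta+\frac12[x,h])$, this gives the proposition.

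Suppose the claim is false. As $D^2u$ is bounded in $B_{3/4}$ and $\psi\eta^2\to\infty$ at $\de B_{3/4}$, there is a least $K>K_0$ for which \eqref{eq.semiclaim} holds. For this $K$, equality occurs at some $p_0\in B_{3/4}$ and $\xi_0=(h_0,\zeta_0)\ne0$.

We compose all functions with the left translation by $p_0$, and so assume $p_0=0$. This affine map preserves \eqref{eq.eps} and \eqref{eq.semiclaim}. Up to universal constants, it also preserves \eqref{eq.W} and the bounds on the derivatives of $\eta$. Replacing $\zeta$ by $\zeta-[x,h]$ in \eqref{eq.semiclaim}, we find that for the translated $u$ the function
\[
J(p,\xi):=u^{\xi\xi}(p)+\psi(p)\cN(p,\xi),\qquad\cN:=|\zeta-[x,h]|^2+\kappa\eta^2|h|^2,
\]
is non-negative and vanishes at $(0,\xi_0)$. We normalise $\cN(0,\xi_0)=1$ and write
\[
\eta_0=\eta(0),\qquad\nu=\kappa\eta_0^2,\qquad T=\psi(0).
\]
Then $|\xi_0|\le\nu^{-1/2}$, $|\zeta_0|\le1$, and
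\begin{equation}\label{eq.T}
T\ge\tfrac12K\eta_0^{-8}\ge\kappa^{-1}\nu^{-4}.
\end{equation}
From now on everything is evaluated at $(0,\xi_0)$, where $Y_i=\de_{x_i}$ and $L=a^{ij}\de_{x_ix_j}+\eps\Delta_z$.

\smallskip\noindent{\bf Step 2:} We show that $\xi_0$ is almost vertical. The derivatives of $\cN$ in $p$ satisfy
\[
\Gamma(\cN)+|L\cN|\le C(\eta_0^{-2}+|h_0|^2).
\]
By \eqref{eq.W} and \eqref{eq.T}, $L\psi\le CT\eta_0^{-2}-2\Sigma$ and $\Gamma(\psi)^{1/2}\le C(T/\eta_0+\sqrt\Sigma)$. The product rule, Young's inequality, and \eqref{eq.lin} now give
\begin{equation}\label{eq.LJ}
0\le LJ\le L(\psi\cN)\le CT(\eta_0^{-2}+|h_0|^2)-\Sigma.
\end{equation}
In particular $\Sigma\le CT/\nu$. Using \eqref{eq.W} and \eqref{eq.T},
\begin{equation}\label{eq.mixed}
|\nabla_x\nabla u|+\sqrt\Sigma\le C\sqrt{T/\nu}\le C\kappa^{1/2}\nu^{3/2}T.
\end{equation}
Writing $\de_{\xi_0}=\xi_0\cdot\nabla$, the condition $\nabla_\xi J=0$ reads
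\begin{equation}\label{eq.eigen}
\nabla_x\de_{\xi_0}u=-T\nu h_0,\qquad\nabla_z\de_{\xi_0}u=-T\zeta_0.
\end{equation}
The first identity and \eqref{eq.mixed} give $|h_0|\le C\kappa^{1/2}\le1$ for small $\kappa$. Consequently $|\zeta_0|^2=1-\nu|h_0|^2\ge1/2$.

\smallskip\noindent{\bf Step 3:} We use the mixed derivatives in $x$ and $h$. The full Hessian of $J$ is non-negative. By \eqref{eq.LJ} and \eqref{eq.mixed},
\[
\de_{x_ix_i}J\le\lambda^{-1}LJ\le CT\eta_0^{-2},\qquad\de_{h_jh_j}J=2\de_{x_jx_j}u+2T\nu\le CT\nu.
\]
It follows that
\begin{equation}\label{eq.small}
|\de_{x_i}\de_{h_j}J|\le C\sqrt\kappa\,T\quad\textrm{for all }i,j.
\end{equation}
On the other hand, direct differentiation gives
\begin{align*}
\de_{x_i}\de_{h_j}u^{\xi\xi}&=2\de_{x_ix_j}\de_{\xi_0}u-[e_i,h_0]\cdot\nabla_z\de_{x_j}u-[e_i,e_j]\cdot\nabla_z\de_{\xi_0}u,\\
\de_{x_i}\de_{h_j}(\psi\cN)&=-2T\,\zeta_0\cdot[e_i,e_j]+2\kappa\,(h_0\cdot e_j)\,\de_{x_i}(\psi\eta^2).
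\end{align*}
The second term on each line is $O(\kappa T)$, by \eqref{eq.mixed} and the bound on $\Gamma(\psi)$. Adding the two lines and using the second identity in \eqref{eq.eigen},
\[
\de_{x_i}\de_{h_j}J=2\de_{x_ix_j}\de_{\xi_0}u-T\,\zeta_0\cdot[e_i,e_j]+O(\kappa T).
\]
The third derivative is symmetric in $i$ and $j$. We subtract the identity with $i$ and $j$ exchanged, and use \eqref{eq.small}, to obtain
\[
|\zeta_0\cdot[e_i,e_j]|\le C\sqrt\kappa\quad\textrm{for all }i,j.
\]
Since $|\zeta_0|^2\ge1/2$, this contradicts \eqref{eq.span} for a small universal $\kappa$.
\end{proof}

\section{$C^{1,\alpha}$ and $C^{2,\alpha}$ estimates}\label{sec.3}

\subsection{Regularity for the vertical gradient}

We stay on a group $\G$ of step two, and denote by $D_r(x)$ the Euclidean balls of $\R^m$. We first prove a growth lemma for sets that are measurable in $x$ and contain a whole ball in $z$.

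\begin{lem}\label{lem.growth}
Let $w\ge0$ be continuous and satisfy $\cM^-(D_Y^2w)\le0$ in $B_3$. Let $|z_0|=1$, and let $E\subset D_1$ be measurable with $|E|\ge|D_1|/2$. If $w(x,z)\ge1$ for all $x\in E$ and $|z-z_0|\le1/20$, then $w\ge c$ in $B_1$, with $c>0$ universal.
\end{lem}

\begin{proof}
For $x\in D_2$ define
\[
v(x)=\min\Big\{1,\ \min_{|z-z_0|\le1/20}\big(w(x,z)+400|z-z_0|^2\big)\Big\}.
\]
This function is continuous and non-negative, and equals $1$ on $E$. Let $\varphi$ touch $v$ from below at $x$. If $v(x)=1$, then $D^2\varphi(x)\le0$. Otherwise the minimum in $z$ is attained at an interior point, where $\varphi-400|z-z_0|^2$ touches $w$ from below. In both cases we find that $\cM^-(D^2v)\le C$ in $D_2$, in the Euclidean viscosity sense.

For small $\rho$, averaging gives $x_1\in D_{1+\rho}$ with $|E\cap D_\rho(x_1)|\ge c\rho^m$. The Euclidean weak Harnack inequality \cite[Theorem 4.8]{CC95} yields
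\[
\inf_{D_\rho(x_1)}v\ge c-C\rho^2,
\]
with $c$ and $C$ independent of $\rho$. Fixing $\rho$, we conclude that $w\ge c_1$ in the Euclidean ball of radius $c_1$ centred at $(x_1,z_0)$, for a universal $c_1\in(0,1)$.

If the lemma were false, there would be functions $w_i$ as in the statement with $\inf_{B_1}w_i\to0$. The lower half-relaxed limit of a subsequence of $\min\{w_i,1\}$ would be a non-negative lower semicontinuous supersolution in $B_3$, which vanishes at some point and is positive on some ball. This is excluded by the strong maximum principle \cite{Bon69,BG19}. Indeed, Hopf's barrier shows that every exterior normal to the zero set is orthogonal to all the fields $Y_i$. By Bony's theorem the zero set is then invariant under their flows, and by Chow's theorem it is all of $B_3$.
\end{proof}

Semiconvexity produces exactly the sets required by this lemma.

\begin{prop}\label{prop.vert}
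Let $u$ be as in Proposition~\ref{prop.semi}, and let $\cO(r)$ be the diameter of the essential range of $\nabla_zu$ in $B_r$. Then
\[
\cO(r)\le C\|u\|_{L^\infty(B_1)}r^\beta\quad\textrm{for }0<r\le1/2,
\]
with $C$ and $\beta\in(0,1)$ universal.
\end{prop}

\begin{proof}
Assume $|u|\le1$, so that $\cO(1/2)\le C$ by Proposition~\ref{prop.Lip}. It is enough to show that
\[
\cO(r)\le\max\{(1-c)\cO(4r),\,C_1r^2\}\quad\textrm{for }r\le1/8.
\]
We may suppose $\cO(4r)\ge C_1r^2$. Let $v=u\circ\delta_r/(r^2\cO(4r))$, which solves an equation of the same type. In $B_4$, the range of $\nabla_zv$ has diameter $1$. If $C_1$ is large, Proposition~\ref{prop.semi} gives $D_z^2v\ge-\frac1{100}I$ there.

Fix a unit vector $\nu\in\R^k$. Subtracting a linear function of $z$ does not change the equation. So we can assume that $0\le\de_\nu v\le1$ in $B_4$, and that the component of $\nabla_zv$ orthogonal to $\nu$ has norm at most $1$. For small $s>0$, the function
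\[
w(x,z)=\frac{v(x,z+s\nu)-v(x,z)}s
\]
takes values in $[0,1]$ in $B_3$. By Lemma~\ref{lem.basic}(a), both $w$ and $1-w$ are supersolutions for $\cM^-$. One of the two sets
\[
E^\pm=\left\{x\in D_1:\ \pm\left(v(x,\tfrac\nu2)-v(x,-\tfrac\nu2)-\tfrac12\right)\ge0\right\}
\]
has measure at least $|D_1|/2$.

Let $x\in E^+$, and let $z'\perp\nu$ with $|z'|\le1/20$. The mean slope of $t\mapsto v(x,z'+t\nu)$ on $[-\frac12,\frac12]$ is at least $\frac12-\frac1{10}$. By semiconvexity, its slope on $[\frac12,2]$ is at least $\frac25-\frac1{40}>\frac14$. Thus $w\ge1/4$ on $E^+\times\{|z-\nu|\le1/20\}$. In the same way, $1-w\ge1/4$ on $E^-\times\{|z+\nu|\le1/20\}$.

We apply Lemma~\ref{lem.growth} to $4w$ or to $4(1-w)$, and let $s\to0$. The oscillation of $\de_\nu v$ in $B_1$ is then at most $1-c$. As $\nu$ is arbitrary, $\cO(r)\le(1-c)\cO(4r)$.
\end{proof}

Let $\alpha_2$ be the exponent in the Evans--Krylov estimate in $\R^m$ \cite[Theorem 6.6]{CC95}, and put $\bar\alpha=\min\{\alpha_2,\beta\}$. To treat both theorems at once, we assume from now on that
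\begin{equation}\label{eq.cases}
\begin{aligned}
\textrm{either }\ &\ell=1\textrm{ and }0<\alpha<\alpha_1,\\
\textrm{or }\ &\ell=2,\ 0<\alpha<\bar\alpha,\textrm{ and all operators are convex.}
\end{aligned}
\end{equation}

\begin{prop}\label{prop.Liou}
Let $F=F(M)$ satisfy \eqref{eq.F}. If $u\in C(\G)$ solves $F(D_Y^2u)=0$ in $\G$ and $|u(p)|\le C(1+\|p\|)^{\ell+\alpha}$, then $u\in\cP_\ell$.
\end{prop}

\begin{proof}
We apply the previous estimates to $u\circ\delta_R$, with $r$ fixed and $R\to\infty$. If $\ell=1$, Proposition~\ref{prop.Lip} gives $|\nabla_zu|\le CR^{\alpha-1}$ in $B_r$, so $\nabla_zu=0$. If $\ell=2$, Proposition~\ref{prop.vert} gives $\cO(r)\le C(r/R)^\beta R^\alpha$, so $\nabla_zu$ is constant, and we subtract a linear function of $z$. We are left with a function of $x$ that solves $F(D^2u)=0$ in $\R^m$ and has growth of order at most $\ell+\alpha$. The Euclidean $C^{\ell,\alpha_\ell}$ estimate in large balls shows that it is a polynomial of degree at most $\ell$.
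\end{proof}

\subsection{Freezing the vector fields}

From here on $\G$ is the free group of step two: $k=m(m-1)/2$, and the vectors $[e_i,e_j]$, $i<j$, are the canonical basis of $\R^k$. In particular, $\bar\alpha$ depends only on $m$, $\lambda$, and $\Lambda$.

A system $X=(X_1,\dots,X_m)$ in an open subset of $\R^{m+k}$ is \emph{free} if the fields $X_i$ and $[X_i,X_j]$, $i<j$, form a basis at each point. For such a system set
\[
E_q(h,\zeta)=\exp\Big(\sum_ih_iX_i+\sum_{i<j}\zeta_{ij}[X_i,X_j]\Big)(q),\qquad\Theta(q,p)=E_q^{-1}(p).
\]
The map $\Theta$ is smooth near the diagonal, where $|\Theta(q,p)|$ is comparable to $|p-q|$. By \cite{NSW85}, $\|\Theta(q,p)\|$ is locally comparable to $d(p,q)$. For $X=Y$ one has $\Theta(q,p)=q^{-1}\cdot p$.

Let $X_i^{q,r}$ be the pull-back of $rX_i$ by $E_q\circ\delta_r$. The approximation theorem of Rothschild and Stein \cite[Theorem 5]{RS76} gives, for all $N$ and $R$,
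\begin{equation}\label{eq.RS}
\|X_i^{q,r}-Y_i\|_{C^N(B_R)}\le C_{N,R}\,r\quad\textrm{for small }r.
\end{equation}
This estimate expresses the vanishing of certain Taylor coefficients at the origin. It is therefore uniform for $q$ in a compact set, with constants controlled by upper bounds on the derivatives of the fields and a lower bound on the determinant of the basis. We call these the bounds on $X$.

We need an estimate that provides compactness. For $F=F(M)$, we say that $|F(D_X^2u)|\le\gamma|D_X^2u|+a$ if test functions $\varphi$ touching $u$ from above satisfy $F(D_X^2\varphi)\ge-\gamma|D_X^2\varphi|-a$, and those touching from below satisfy $F(D_X^2\varphi)\le\gamma|D_X^2\varphi|+a$.

\begin{lem}\label{lem.Holder}
Let $X$ be free in a neighbourhood of $\overline{B_1}$, and let $F=F(M)$ satisfy \eqref{eq.F}. There is a universal $\gamma_0>0$ with the following property. If $u\in C(B_1)$, $|u|\le1$, and
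\[
|F(D_X^2u)|\le\gamma_0|D_X^2u|+1\quad\textrm{in }B_1,
\]
then $|u(p)-u(q)|\le C|p-q|^{1/4}$ in $B_{1/2}$. The constant $C$ depends only on $m$, $\lambda$, $\Lambda$, and the bounds on $X$.
\end{lem}

\begin{proof}
{\bf Step 1:} For $\xi=(h,\zeta)$ let
\[
\phi(\xi)=\|\xi\|^{1/2}+A\left(|h|^2+\kappa^2\|\xi\|^2\right)^{1/4},\qquad\Psi_0(p,q)=\phi(q^{-1}\cdot p).
\]
We find universal $A\ge1$ and $\kappa,c_1>0$ such that
\begin{equation}\label{eq.strict}
\cC\Psi_0\le-c_1\quad\textrm{when }\|q^{-1}\cdot p\|=1.
\end{equation}
Along the path \eqref{eq.path}, put $R=|h|^4+|\zeta|^2$ and $g=|h|^2+\kappa^2R^{1/2}$. At $s=0$ we have $R=1$ and
\begin{gather*}
\dot R=O(|h|),\qquad\ddot R=2\zeta\cdot[e,e']+O(|h|^2),\\
\dot g=2h\cdot(e-e')+O(\kappa^2|h|),\qquad\ddot g=2|e-e'|^2+O\big(\kappa^2(|e-e'|+|h|^2)\big).
\end{gather*}
Since $\phi=R^{1/8}+Ag^{1/4}$,
\[
\Psi_0''(e,e')=\frac14\zeta\cdot[e,e']+O(|h|^2)+\frac A4g^{-3/4}\Big(\ddot g-\frac{3\dot g^2}{4g}\Big).
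\]
As $g\ge\kappa^2$, we get $\Psi_0''(e,e)\le C|h|^2$ provided $A\kappa^{1/2}\le1$.

$\bullet$ If $|h|\ge4\kappa$, we use the reflection along $h$. Then $\ddot g=8+O(\kappa^2)$ and $\frac34\dot g^2/g\ge12\cdot\frac{16}{17}-C\kappa^2$. For small $\kappa$ the difference is at most $-3$. Since $g\le2$, we get $\cC\Psi_0\le C-cA$. We fix $A$ so that this is at most $-1$.

$\bullet$ If $|h|\le4\kappa$, then $|\zeta|\ge1/2$. We use the rotation associated with $\zeta$, with $\theta=\kappa^{7/4}$. By \eqref{eq.rot},
\[
\cC\Psi_0\le-c\theta+C\kappa^2+CA\kappa^{-3/2}(\theta^2+\kappa^2\theta+\kappa^4)\le-c\kappa^{7/4}+CA\kappa^2.
\]
A small $\kappa$ now gives \eqref{eq.strict}.

\smallskip\noindent{\bf Step 2:} Fix $q_0\in B_{1/2}$, and consider
\[
u(p)-u(q)-K\phi(\Theta(q,p))-C_2|q-q_0|^2
\]
for $p,q\in\overline{B_{7/8}}$ with $|p-q|\le c_2$. Here $c_2$ is so small that $\Theta$ is defined, and $C_2$ is so large that the last term forces $q\in B_{3/4}$ wherever the expression is positive. It suffices to show that the expression is non-positive for large $K$, and then to take $q=q_0$.

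Suppose it has a positive maximum at $(p,q)$. Then $r=\|\Theta(q,p)\|$ satisfies $0<r\le4/K^2$, so the maximum is interior. Let $\Phi=E_q\circ\delta_r$, $X'=X^{q,r}$, and $v=u\circ\Phi/(Kr^{1/2})$. For a rescaled operator $G$ satisfying \eqref{eq.F},
\[
|G(D_{X'}^2v)|\le\gamma_0|D_{X'}^2v|+1/K.
\]
Moreover, $v(p')-v(q')-\Psi(p',q')$ has a local maximum at a point with $q'=0$ and $\|p'\|=1$, where
\[
\Psi(p',q')=\phi(\Theta'(q',p'))+\frac{C_2|\Phi(q')-q_0|^2}{Kr^{1/2}}.
\]
Here $\Theta'(q',p')=\delta_{1/r}\Theta(\Phi(q'),\Phi(p'))$ is the map $\Theta$ of the system $X'$. By \eqref{eq.RS}, the smooth dependence of flows, and the inverse function theorem, $\Theta'(q',p')\to(q')^{-1}\cdot p'$ locally in $C^2$ as $r\to0$. The first and second derivatives of $\Phi$ are $O(r)$. Hence those of $\Psi-\Psi_0$ at the maximum point are $o(1)$ as $K\to\infty$.

Apply Lemma~\ref{lem.two} with $\tau=c_1/(4m\Lambda)$. For large $K$ the jets are universally bounded. By \eqref{eq.RS}, their horizontal Hessians with respect to $X'$ are $M_Y+o(1)$ and $N_Y+o(1)$. The inequalities for $v$, together with \eqref{eq.two2} and \eqref{eq.strict}, give
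\[
-C\gamma_0-o(1)\le G(M_Y)-G(N_Y)\le\cM^+(M_Y-N_Y)\le-\frac{c_1}2+o(1),
\]
with $C$ universal. This is impossible if $\gamma_0$ is small and $K$ is large.
\end{proof}

\subsection{Proof of Theorems~\ref{thm.1} and \ref{thm.2}}

The Liouville theorem and the H\"older estimate combine into an approximation lemma.

\begin{lem}\label{lem.comp}
Assume \eqref{eq.cases}. Let $X$ be free in $\Omega$, let $\Omega'\Subset\Omega$, and let $C_0\ge1$. There is $\gamma\in(0,1)$ with the following property. Let $F=F(M)$ satisfy \eqref{eq.F}, and let $X'=X^{q,r}$ with $q\in\Omega'$ and $r\le\gamma^2$. Suppose that $v\in C(B_{1/\gamma})$ satisfies
\[
|F(D_{X'}^2v)|\le\gamma|D_{X'}^2v|+\gamma\ \textrm{ in }B_{1/\gamma},\qquad
\sup_{B_R}|v|\le C_0R^{\ell+\alpha}\ \textrm{ for }1\le R\le1/\gamma.
\]
Then there is $P\in\cP_\ell$ with $F(D_Y^2P)=0$ and $|v-P|\le1/8$ in $B_1$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $v_i,F_i,q_i,r_i$ with $\gamma_i\to0$. For fixed $R\ge1$ and large $i$, Lemma~\ref{lem.Holder} applies to $v_i\circ\delta_R/(C_0R^3)$ and to the system $X^{q_i,Rr_i}$, whose bounds are uniform by \eqref{eq.RS}. So, along a subsequence, $v_i\to v$ locally uniformly in $\G$, and $F_i\to F$ locally uniformly. By \eqref{eq.RS} and the stability of viscosity solutions, $F(D_Y^2v)=0$ in $\G$. Proposition~\ref{prop.Liou} gives $v\in\cP_\ell$.

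By ellipticity there are $t_i\to0$ with $F_i(D_Y^2v+t_iI)=0$, and $t_i=0$ if $\ell=1$. For large $i$, the polynomial $v+\frac12t_i|x|^2$ has the required properties, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm.1} and \ref{thm.2}]
Take $\ell=2$ for Theorem~\ref{thm.1} and $\ell=1$ for Theorem~\ref{thm.2}. Let $K\ge1$ be the sum in parentheses in the corresponding estimate. We first reduce to a free system, then expand $u$ at each point, and finally compare the expansions at different points.

\smallskip\noindent{\bf Step 1:} The statements are local. By the lifting theorem \cite[Theorem 4]{RS76}, near any point one can add variables $y$ so that fields of the form
\[
\tilde X_i=X_i+\sum_la_{il}(p,y)\de_{y_l}
\]
are a free system. The function $u$, regarded as a function of $(p,y)$, solves the lifted equation. Indeed, let $\varphi$ touch it from above at $(p_0,y_0)$. After adding $t|y-y_0|^2$, with $t>0$ small, we have $D_y^2\varphi>0$. The local minimum $\bar\varphi(p)=\min_y\varphi(p,y)$ is then $C^2$ and touches $u$ from above at $p_0$. Since $\bar\varphi\le\varphi$ with equality at the point, $D_X^2\bar\varphi\le D_{\tilde X}^2\varphi$ there, and we let $t\to0$. Test functions from below are treated in the same way.

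Horizontal curves of $\tilde X$ project to horizontal curves of $X$, and short horizontal curves of $X$ lift with the same controls. Thus the hypotheses pass to $\tilde X$, and the conclusions pass back to $X$. We may therefore assume that $X$ is free. We also enlarge $\Omega'$ slightly.

\smallskip\noindent{\bf Step 2:} We show that for each $q\in\Omega'$ there is $P_q\in\cP_\ell$, with coefficients bounded by $CK$, such that $\Pi_q:=P_q\circ\Theta(q,\cdot)$ satisfies
\begin{equation}\label{eq.exp}
|u(p)-\Pi_q(p)|\le CK\,d(p,q)^{\ell+\alpha}\quad\textrm{for }d(p,q)\le c,
\end{equation}
and such that $F(D_X^2\Pi_q(q),q)=f(q)$ if $\ell=2$.

The constants will be chosen in the order $C_0$, $\gamma$, $\gamma_1$, $\rho$. The first depends only on $m$ and $\alpha$, the second is given by Lemma~\ref{lem.comp}, and $\rho\le\gamma_1\le\gamma^2$ are small. Put $X'=X^{q,\rho}$, $\mu=\gamma_1\rho^2/K$, and
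\[
U=\frac{\gamma_1}K\,u\circ E_q\circ\delta_\rho,\qquad F_0(M)=\mu\big(F(M/\mu,q)-(\ell-1)f(q)\big).
\]
Then $|U|\le\gamma_1$ and $|F_0(0)|\le\gamma_1$. If $\rho$ is small, \eqref{eq.osc} and the assumption on $f$ give
\begin{equation}\label{eq.frozen}
|F_0(D_{X'}^2U)|\le\gamma_1r^{(\ell-1)\alpha}|D_{X'}^2U|+\gamma_1r^{\ell+\alpha-2}\quad\textrm{in }B_r,\quad0<r\le1.
\end{equation}
Also, for $P\in\cP_\ell$ with coefficients bounded by $C_0$,
\begin{equation}\label{eq.polerr}
|D_{X'}^2P-D_Y^2P|\le CC_0\rho r\quad\textrm{in }B_r,\quad0<r\le1.
\end{equation}
Indeed, the difference is $O(C_0\rho)$ in $C^1(B_1)$ by \eqref{eq.RS}. It vanishes at the origin, because for $h\in\R^m$ the line $s\mapsto(sh,0)$ is an integral curve of both $\sum h_iX_i'$ and $\sum h_iY_i$.

Let $r_i=2^{-i}$. We construct $P_i\in\cP_\ell$, $i\ge0$, with
\begin{equation}\label{eq.ind}
F_0(D_Y^2P_i)=0,\qquad|U-P_i|\le r_i^{\ell+\alpha}\ \textrm{ in }B_{r_i}.
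\end{equation}
As long as $r_i\ge\gamma/2$ we take $P_i=\frac t2|x|^2$, where $F_0(tI)=0$. Here $|t|\le C\gamma_1$, and $t=0$ if $\ell=1$, so \eqref{eq.ind} holds if $\gamma_1$ is small.

Suppose that $P_0,\dots,P_i$ have been found and that $r_i<\gamma$. For $j<i$ we have $|P_{j+1}-P_j|\le2r_j^{\ell+\alpha}$ in $B_{r_{j+1}}$. Thus the part of $P_{j+1}-P_j$ that is homogeneous of degree $a$ under the dilations has coefficients at most $Cr_j^{\ell+\alpha-a}$. Summing in $j$, we obtain $C_0=C_0(m,\alpha)$ which bounds the coefficients of $P_i$ and satisfies
\[
|U-P_i|\le C_0r^{\ell+\alpha}\ \textrm{ in }B_r,\qquad r_i\le r\le1.
\]
Define $X''=X^{q,\rho r_i}$ and
\[
v=\frac{(U-P_i)\circ\delta_{r_i}}{r_i^{\ell+\alpha}},\qquad
G(M)=r_i^{2-\ell-\alpha}F_0\left(D_Y^2P_i+r_i^{\ell+\alpha-2}M\right).
\]
The operator $G$ satisfies \eqref{eq.F}, and $v$ has the growth required in Lemma~\ref{lem.comp}. We use \eqref{eq.frozen} and \eqref{eq.polerr} with $r=r_i/\gamma$. Recalling that $\ell+\alpha<3$, and that $D_Y^2P_i=0$ when $\ell=1$, we get
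\[
|G(D_{X''}^2v)|\le\gamma_1|D_{X''}^2v|+CC_0\gamma_1/\gamma\quad\textrm{in }B_{1/\gamma}.
\]
If $\gamma_1$ is small, Lemma~\ref{lem.comp} gives $P\in\cP_\ell$ with $G(D_Y^2P)=0$ and $|v-P|\le1/8$ in $B_1$. Then
\[
P_{i+1}=P_i+r_i^{\ell+\alpha}P\circ\delta_{1/r_i}
\]
satisfies \eqref{eq.ind}.

By the same bounds on the coefficients, the $P_i$ converge to some $P_\infty\in\cP_\ell$, with $F_0(D_Y^2P_\infty)=0$ and $|U-P_\infty|\le C_0r^{\ell+\alpha}$ in $B_r$ for all $r\le1$. Returning to the original variables gives \eqref{eq.exp}. The identity at $q$ follows from $D_{X'}^2P_\infty(0)=D_Y^2P_\infty$.

\smallskip\noindent{\bf Step 3:} Let $p,q\in\Omega'$, with $r=d(p,q)$ small, and set
\[
g=(\Pi_p-\Pi_q)\circ E_p\circ\delta_r.
\]
By \eqref{eq.exp}, $|g|\le CKr^{\ell+\alpha}$ in $B_1$. The functions $\Pi_p$ and $\Pi_q$ are smooth, with derivatives of each order bounded by $CK$. By Taylor's formula, $g$ differs from an element of $\cP_\ell$ by $O(Kr^{\ell+1})$ in $C^2(B_1)$. All norms on $\cP_\ell$ are equivalent, so $\|g\|_{C^2(B_1)}\le CKr^{\ell+\alpha}$.

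For a product $X^I$ of $|I|\le\ell$ of the fields, define $u_I(p)=X^I\Pi_p(p)$. The bound on $g$ gives
\[
|u_I(p)-X^I\Pi_q(p)|\le CK\,d(p,q)^{\ell+\alpha-|I|}.
\]
Hence every $u_I$ is $\alpha$-H\"older continuous with respect to $d$, with norm at most $CK$. If $|I|<\ell$, the same inequality shows that $u_I$ is differentiable along $X_i$ at $q$, with derivative $X_iX^I\Pi_q(q)$. Since $u_\emptyset=u$, we conclude that $X^Iu=u_I$ for all $|I|\le\ell$. This proves both estimates. When $\ell=2$, it also shows that \eqref{eq.main} holds at every point.
\end{proof}

It remains to deduce the corollary.

\begin{proof}[Proof of Corollary~\ref{cor.1}]
Existence and uniqueness are Lemma~\ref{lem.basic}(b), and Theorem~\ref{thm.1} gives the $C_Y^{2,\alpha}$ regularity.

Let $F$ be smooth. We use the linear interior estimate of \cite{Xu92,BB07}. For symmetric elliptic coefficients $a^{ij}\in C_Y^{0,\alpha}$, it bounds the local $C_Y^{2,\alpha}$ norm of $w$ by $\|w\|_{L^\infty}+\|a^{ij}Y_iY_jw\|_{C_Y^{0,\alpha}}$. In step two, $C_Y^{2,\alpha}$ functions are $C^1$. The quotients $(u(s\xi\cdot p)-u(p))/s$ are therefore locally bounded, and they solve homogeneous linear equations of this type. It follows that the right invariant derivatives of $u$ are locally $C_Y^{2,\alpha}$.

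Suppose the same is known for right invariant derivatives up to order $j\ge1$. Differentiate the equation $j$ times and take one more difference quotient. This gives a linear equation whose right-hand side is locally bounded in $C_Y^{0,\alpha}$, so the claim holds for order $j+1$. The right invariant fields span the tangent space at each point, and hence $u$ is smooth.
\end{proof}

\end{document}
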